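\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}

\renewcommand{\emph}{\textbf}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\divisor}{\operatorname{div}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}

\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
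\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}

\begin{document}

\title[Noncrossed products and decomposability]{Noncrossed products and decomposability in the Brauer group of a $p$-adic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Brauer group, $p$-adic curves, noncrossed products, indecomposable algebras}
\subjclass[2020]{16K (primary), 14G (secondary)}

\begin{abstract}
Let $X$ be a curve of genus $g\ge1$ with good reduction over an unramified extension of $\QQ_p$. Assume that $p>2g$ and that $p$ does not divide the class number of the special fiber. We show that every class in $\Br(X)$ of period $p^r\ge p^2$ which still has order $p^r$ modulo constants is the class of a noncrossed product of degree $p^r$. For curves with good reduction over any $p$-adic field, we prove that period equals index in $\Br(X)$ if $p\ge 2g$, and that this bound is sharp. Finally, for every $p$-adic curve and every prime $\ell$, including $\ell=p$, we show that a division algebra $D$ of $\ell$-power degree over its function field is decomposable if and only if $\ind D^{\otimes\ell}=(\ind D)/\ell^2$, and we determine the periods and indices of the indecomposable ones.
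\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a finite extension $K$ of $\QQ_p$. Let $X$ be a \emph{$p$-adic curve}, that is, a smooth projective geometrically connected curve over $K$, and let $F=K(X)$. Starting with \cite{Sal97}, a detailed theory has been built for $F$-division algebras of degree prime to $p$ (see \cite{HHK}, \cite{BMT}, \cite{BT}, \cite{BMT2}). For $p$-power degree, the index is known to divide the square of the period \cite{PS}. In \cite{Ten}, Tengan took up two finer questions in the $p$-primary case: which classes of $\Br(X)$ are cyclic, and which $F$-division algebras are indecomposable. This paper addresses both.

Regarding the first question, Tengan proved that all classes of period prime to $p$ are cyclic when $X$ has good reduction, and he obtained cyclicity in $p$-power period for Tate curves over $\QQ_p$. The $p$-primary part for curves with good reduction was left open. It turns out to behave in the opposite way. A division algebra is a \emph{noncrossed product} if none of its maximal subfields is Galois over the center. The first examples are due to Amitsur \cite{Ami}. Others were found over $\QQ(t)$ by Brussel \cite{Bru95}, and over $F$ in \cite{BMT} and \cite{BT}, in degree prime to $p$. Suppose that $K/\QQ_p$ is unramified, that $X$ has good reduction and genus $g\ge 1$, that $p>2g$, and that $p$ does not divide the class number of the special fiber. In theorem~\ref{thm:noncrossed} we show that \textit{every} class in $\Br(X)$ of period $p^r\ge p^2$ whose order modulo $\Br(K)$ is also $p^r$ is a noncrossed product of degree $p^r$. For instance, let $E$ be the curve $y^2=x^3-x$ over $\QQ_p$, with $p$ any odd prime. The $p$-primary classes of $\Br(E)$ that vanish at the origin form a group $\QQ_p/\ZZ_p$, and all of them outside the subgroup of order $p$ are noncrossed products.

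For this we need to know the index of an unramified class. In theorem~\ref{thm:perind} we prove that period equals index in $\Br(X)$ whenever $X$ has good reduction and $p\ge2g$, for any $K$. The bound is exact: for every $g$ and every $p<2g$, theorem~\ref{thm:sharp} gives a curve of genus $g$ with good reduction and a class in $\Br(X)$ of period $p$ and index $p^2$. In equal characteristic, Zhao \cite{Zhao} has a related equality for classes of period $p$ with small Swan conductor.

We turn to the second question. A division algebra is \emph{decomposable} if it is a tensor product of two division algebras of smaller degree. Let $D$ have $\ell$-power degree, with $\ell$ prime. A standard argument, going back to Albert and Saltman \cite{Sal79}, shows that $D$ is indecomposable if $\ind D^{\otimes\ell}=(\ind D)/\ell$. It was used in \cite{BMT} and \cite{BT} to produce indecomposable $F$-algebras of period $\ell^a$ and index $\ell^b$ for $\ell\ne p$ and $a\le b\le 2a-1$. For $\ell=p$, Tengan obtained the single pair $(p^2,p^3)$, assuming $p$ odd, good reduction and $\mu_{p^2}\subset K$. In theorem~\ref{thm:dec} we show that over $F$ this sufficient condition is also \textit{necessary}, for all $X$ and all $\ell$. For $\ell\neq p$ and index equal to the square of the period, this follows from \cite{BMT2}; decomposability over discretely henselian fields was studied in \cite{Bru96}. In theorem~\ref{thm:sequences} we find all sequences $(\ind D^{\otimes\ell^i})_{i\ge0}$ that occur. Thus for every $X$ and $\ell$ there is an indecomposable algebra of period $\ell^a>1$ and index $\ell^b$ exactly when $a\le b\le2a-1$.

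The upper bounds for the index rest on section~\ref{sec:index}, where we reduce its computation to the components of special fibers. Away from $p$ such a reduction is due to Reddy and Suresh \cite{RS}.

\section{Notation and setup}

In all that follows,
\begin{itemize}
\item $K$ is a finite extension of $\QQ_p$, with ring of integers $R$, uniformizer $\pi$ and residue field $k$;
\item $X$ is a $p$-adic curve of genus $g$ over $K$, and $F=K(X)$;
\item a \emph{model} is a regular flat projective $R$-scheme $\XX$ with generic fiber $X$, whose special fiber $\XX_s$ has regular components with normal crossings;
\item for a point $y\in\XX_s$, closed or not, $\kappa(y)$ is its residue field and $F_y$ is the fraction field of the completion of $\OO_{\XX,y}$;
\item $\Omega$ is the set of valuations $v$ of $F$, of any rank, that extend the valuation of $K$, and $F_v$ is the henselization of $F$ at $v$.
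\end{itemize}
A component $C$ of $\XX_s$, its generic point and its valuation share the same letter. The valuations obtained in this way are called \emph{divisorial}. The closed points $P\in C$ are the places of the global field $\kappa(C)$, and the \emph{branch field} $F_{C,P}$ is the completion of $F_P$ along $C$. The \emph{constant extension} of degree $n$ of $F_P$ or $F_{C,P}$ is the one induced by the extension of degree $n$ of the finite field $\kappa(P)$. A non-divisorial $v\in\Omega$ has residue field algebraic over $k$, so its center on any model is a closed point.

We write $\ind_y\alpha$ and $\ind_v\alpha$ for the index of $\alpha\in\Br(F)$ over $F_y$ and $F_v$. By Artin approximation \cite{Artin}, $\ind_y\alpha$ is also the index over $\Frac\OO_{\XX,y}^h$. Hence $\ind_v\alpha$ divides $\ind_y\alpha$ if $v$ has center $y$, with equality if $y$ is a component. Finally, $|z|$ is the order of a group element $z$, and $(\chi,f)$ is the cyclic class defined by a character $\chi$ and a nonzero element $f$.

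\section{Some auxiliary facts}

\subsection{Ramification}

Let $H$ be a henselian discretely valued field of characteristic $0$, with uniformizer $s$ and residue field $\kappa$. A class $\beta\in\Br(H)$ is \emph{tame} if an unramified extension splits it, and \emph{wild} otherwise. Classes of period invertible in $\kappa$ are tame. A tame class has a Witt decomposition, and its index is given by Nakayama's formula (\cite{JW}, theorem~5.15):
\begin{equation}\label{eq:witt}
\beta=A+(\chi,s),\qquad \ind\beta=|\chi|\cdot\ind A_{\kappa(\chi)}
\end{equation}
Here $A\in\Br(\kappa)$ and $\chi\in H^1(\kappa,\QQ/\ZZ)$, and their orders divide $\per\beta$. If $\kappa$ is a global function field and $\beta$ is $\ell$-primary, class field theory turns this into
\begin{equation}\label{eq:nak}
\ind\beta=|\chi|\cdot\max_P\,\max\bigl(1,\,|A_P|/|\chi_P|\bigr)
\end{equation}
where $A_P$ and $\chi_P$ are the restrictions to the completion of $\kappa$ at the place $P$.

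For the next lemma see \cite{Kato79}, \S4, lemma~5, and \cite{Kato89}, \S6.

\begin{lemma}[Kato]\label{lemma:kato}
Suppose that $\kappa$ has characteristic $p$ and $[\kappa:\kappa^p]=p$. Let $\gamma\in\Br(H)$ be wild of period $p$.
\begin{enumerate}[(i)]
\item $\ind\gamma=p$.
\item If $\kappa$ is a global field, there is a principal unit $f\in H$ such that $f\cup\gamma\ne0$ in $H^3(H,\mu_p^{\otimes2})$.
\end{enumerate}
\end{lemma}

\begin{corollary}\label{cor:wild}
With $\kappa$ as in the lemma, let $\alpha\in\Br(H)$ be $p$-primary, and let $j\ge0$ be minimal such that $p^j\alpha$ is tame. Then $\ind\alpha=p^j\ind(p^j\alpha)$. In particular $\ind\alpha=p\ind(p\alpha)$ if $\alpha$ is wild.
\end{corollary}

\begin{proof}
Multiplication by $p$ lowers the index of a nonzero $p$-primary class, which gives one divisibility. For the other, split $p^j\alpha$ by an unramified extension of degree $\ind(p^j\alpha)$. This does not change $j$, so we may assume $p^j\alpha=0$ and $j\ge1$. By the lemma, an extension $L$ of degree $p$ splits $p^{j-1}\alpha$. If $j\ge2$ then $p^{j-2}\alpha$ stays wild over $L$, as one sees by corestricting from $LH_{\rm nr}$ to the maximal unramified extension $H_{\rm nr}$ of $H$. Now use induction on $j$.
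\end{proof}

Suppose in addition that $H$ contains a primitive $p$-th root of unity $\zeta$. Put $\lambda=\zeta-1$, and let $e'$ be the valuation of $\lambda^p$. For $i>0$, let $U^i\subset\Br(H)[p]$ be generated by the symbols $(1-s^ix,y)$ with $x$ integral. By Bloch and Kato (\cite{BK}, \S\S4--5), for $0<i<e'$ there is a homomorphism on $U^i/U^{i+1}$, the \emph{leading form}, such that
\begin{equation}\label{eq:form}
(1-s^ix,\,s^nu)\longmapsto(d\bar x+i\bar x\dlog s)\wedge(\dlog\bar u+n\dlog s)\ \in\ \Omega^1_\kappa\wedge\dlog s
\end{equation}
for all units $u$.

\subsection{Duality and reciprocity}

For $\alpha\in\Br(X)$, the rule $\psi_\alpha(\sum n_xx)=\sum n_x\inv\alpha(x)$ defines a character of $\Pic(X)$. By Lichtenbaum's duality \cite{Lich}, the map $\alpha\mapsto\psi_\alpha$ identifies $\Br(X)[n]$ with the dual of $\Pic(X)/n$. The classes coming from $\Br(K)$ correspond to the characters that factor through the degree.

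For a component $C$ of a model, Kato (\cite{Kato86}, \S1) defines a residue map $\partial_C\colon H^3(F,\mu_n^{\otimes2})\to\Br(\kappa(C))$ for every $n$, including multiples of $p$. It factors through an injective map on $H^3(F_C,\mu_n^{\otimes2})$. Let $\beta$ be tame at $C$, written as in \eqref{eq:witt}, and let $f\in F^\times$. Then
\begin{equation}\label{eq:residue}
\begin{aligned}
\partial_C(f\cup\beta)&=\pm\ord_C(f)\,A&&\text{over }\kappa(\chi)\\
\partial_C(f\cup\beta)&=\pm(\chi,\bar f)&&\text{if }\ord_C(f)=0
\end{aligned}
\end{equation}
Kato's residues form a complex: at each closed point of the model, the local invariants of the residues along all branches of prime divisors add up to zero.

Suppose now that the model is obtained from a smooth one by blowing up closed points, so that its components form a tree. For $P\in C$, let $T_P$ be the union of $P$ and of the components that $P$ separates from $C$. Let $\divisor_Pf$ be the part of the divisor of $f$ on $X$ that specializes into $T_P$.

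\begin{lemma}\label{lemma:tree}
For $\beta\in\Br(X)$ we have $\inv_P\partial_C(f\cup\beta)=\pm\psi_\beta(\divisor_Pf)$.
\end{lemma}

\begin{proof}
Add up Kato's relation over the closed points of $T_P$. Each component contained in $T_P$ contributes zero, by global reciprocity. A closed point $x\in X$ specializing into $T_P$ contributes $\ord_x(f)\inv\beta(x)$, up to a fixed sign. The only other term comes from $C$.
\end{proof}

\subsection{Patching}

By \cite{HHK}, theorem~5.1, and \cite{HHK2}, \S9, for every model and every $\alpha\in\Br(F)$,
\begin{equation}\label{eq:hhk}
\ind\alpha=\lcm_{y\in\XX_s}\ind_y\alpha
\end{equation}
with no restriction on the period. We need the following variant (compare \cite{HHKP}). Give $\Omega$ its constructible topology. It is compact, and the valuations centered in a given constructible subset of a special fiber form an open set.

\begin{lemma}\label{lemma:valuations}
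Each $v\in\Omega$ has a neighborhood on which the local indices of $\alpha$ divide $\ind_v\alpha$. Moreover $\ind\alpha=\lcm_{v\in\Omega}\ind_v\alpha$.
\end{lemma}

\begin{proof}
The henselized ring of $v$ is the union of the henselized local rings at its centers. So on some model the center $y$ has an \'etale neighborhood, with trivial residue extension, over whose function field $\alpha$ has index $\ind_v\alpha$. It is also such a neighborhood for all points of a dense open subset $W\subset\overline{\{y\}}$. The valuations centered in $W$ form the required neighborhood of $v$. Finitely many of these cover $\Omega$. Apply \eqref{eq:hhk} to a model dominating the corresponding ones.
\end{proof}

Let $C$ be a component, let $S\subset C$ be a nonempty finite set containing the points where $C$ meets other components, and put $U=C\smallsetminus S$. Let $\hat R_U$ be the $\pi$-adic completion of the ring of functions regular along $U$, and let $F_U$ be its fraction field.

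\begin{lemma}\label{lemma:patch}
Let $\gamma\in\Br(F_U)$. Suppose that for each $P\in S$ the constant extension of degree $n_P$ of $F_{C,P}$ splits $\gamma$. Then $\gamma$ comes from a class in $\Br(F)$ that is trivial over $F_y$ for all $y\notin C$, and that is split by the constant extension of degree $n_P$ of $F_P$ for all $P\in S$.
\end{lemma}

\begin{proof}
Over $F_{C,P}$ we have $\gamma=(\theta_P,f)$, where $\theta_P$ defines the constant extension. Choose $f_P\in F_P^\times$ close to $f$ on this branch, and close to $1$ on the other branch at $P$, if there is one. Take $\gamma$ on $U$, the class $(\theta_P,f_P)$ at each $P\in S$, and $0$ on all remaining patches. These classes agree on all branches. Hence they come from $\Br(F)$, by patching of central simple algebras (\cite{HH}, theorem~7.1, and \cite{HHK2}, \S3).
\end{proof}

\section{The index at non-divisorial valuations}\label{sec:index}

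At divisorial valuations the index is given by \eqref{eq:nak} and corollary~\ref{cor:wild}. In this section we deal with the remaining ones.

\begin{theorem}\label{thm:local}
If $v\in\Omega$ is not divisorial, then period equals index in $\Br(F_v)$.
\end{theorem}

Put $E=F_v$. Its finite extensions are fields of the same kind. So it suffices to show that a class $\gamma$ of prime period $\ell$ has index $\ell$, and we may assume $\mu_\ell\subset K$.

Suppose first that $v$ has rank two. Then $E$ is henselian for a discrete valuation whose residue field $\kappa$ is itself a henselian discretely valued field with finite residue field. If $\gamma$ is wild, apply lemma~\ref{lemma:kato}. If it is tame, apply \eqref{eq:witt}, noting that every extension of $\kappa$ of degree $\ell$ splits $A$.

From now on $v$ has rank one. By \cite{MS}, $\gamma$ is a sum of symbols, whose entries we may take in $F$. Choose a model and regular parameters $s,t$ at the center of $v$ such that $\pi$ and all these entries are units times Laurent monomials in $s,t$. Let $(B,\mm)$ be the henselized local ring there, a subring of $E$. Let $T\subset B^\times$ be the finite cyclic group of roots of unity of order prime to $p$.

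If $\ell\ne p$, then $\gamma=r(s,t)+(c,s^it^j)$ with $c\in T$. For $r\not\equiv0\pmod\ell$ this equals $(c^js^r,c^{-i/r}t)$, so $\gamma$ is always a symbol.

We are left with $\ell=p$. Our tools are the following consequence of the Steinberg relation,
\begin{equation}\label{eq:steinberg}
(1-x,\,1-y)=\Bigl(1-xy,\ -x\,\frac{1-y}{1-x}\Bigr)
\end{equation}
and a sequence of blow-ups modeled on Kato's treatment of characters in \cite{Kato94}. Recall that $1-x$ is a $p$-th power in $E$ if $v(x)>v(\lambda^p)$. Moreover, a single unramified extension of degree at most $p$ splits all symbols $(1-x,y)$ with $v(x)\ge v(\lambda^p)$.

Let $M$ be a finitely generated monoid of Laurent monomials containing $s$ and $t$, with $v>0$ on $M\smallsetminus\{1\}$. Localize $B[M]$ at the ideal $\nn$ generated by $M\smallsetminus\{1\}$. For an ideal $I\subset\nn$ generated by monomials, let $S(I)\subset\Br(E)[p]$ be generated by the symbols $(1-x,s)$ and $(1-x,t)$ with $x\in I$. For large $N$ the elements of $1+\nn^N$ are $p$-th powers in $E$. Modulo these, $1+I$ is generated by the elements $1-c\mu$, with $c\in T$ and $\mu\in I$ a monomial. Applying \eqref{eq:steinberg} repeatedly to such generators, we obtain
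\begin{equation}\label{eq:IJ}
(1+I,\,1+J)\subset S(IJ)
\end{equation}

\begin{lemma}\label{lemma:symbol}
Let $\gamma=\gamma_0+\sum_h(1-c_h\mu_h,\nu_h)$, with $c_h\in T$ and Laurent monomials $\mu_h,\nu_h$. Suppose that either
\begin{enumerate}[(i)]
\item $\gamma_0=(1-c\mu,\nu)$, where $c\in T$, $v(\mu)>0$, and $\mu,\nu$ generate the Laurent monomials modulo $p$-th powers; or
\item $\gamma_0=(s^r,t)$ with $p\nmid r$, in which case we put $\mu=1$.
\end{enumerate}
If $v(\mu_h)>v(\mu)$ for all $h$, then $\gamma$ is a symbol.
\end{lemma}

\begin{proof}
Let $M$ be generated by $s$, $t$, $\mu$ and the $\mu_h/\mu$. In case (i), we show by induction on $n\ge1$ that $\gamma\equiv(f,f')$ modulo $S(\mu\nn^n)$, for some $f\in1-c\mu+\mu\nn$ and $f'\in\nu(1+\nn)$. This holds for $n=1$. The group $S(\mu\nn^n)$ is generated by the symbols $(1-x,\nu)$ and $(1-x,\mu)$ with $x\in\mu\nn^n$. Work modulo $S(\mu\nn^{n+1})$, using \eqref{eq:steinberg} and \eqref{eq:IJ}. Multiplying $f$ by $1-x$ adds the first symbol to $(f,f')$, and multiplying $f'$ by $1-x/c\mu$ adds the second. This completes the induction, and $S(\mu\nn^n)=0$ for large $n$. In case (ii), take $f\in s^r(1+\nn)$ and $f'\in t(1+\nn)$, and correct both by elements of $1+\nn^n$.
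\end{proof}

Next we put $\gamma$ into a normal form. Let $w$ be an additive total order on the monomials, with $w(s),w(t)>0$. We also apply it to $p$ and $\lambda$, which are monomials up to units. By \eqref{eq:IJ} for the ring $B$, the class $\gamma$ is the sum of a multiple of $(s,t)$ and of terms $(1-c\mu,s)$, $(1-c\mu,t)$ with $\mu=s^it^j\in\mm$. We discard terms with $\mu\in\mm^N$, where $N$ is as large as we please. We treat the others in increasing order of $w(\mu)$, as long as $w(\mu)<w(\lambda^p)$.
\begin{itemize}
\item Suppose $\mu$ is not a $p$-th power. Put $\mu^*=t$ if $p\nmid i$, and $\mu^*=s$ otherwise. Since $(1-c\mu,\mu)=0$, the terms involving $\mu$ combine modulo $S(\mu\mm)$ into at most one term $(1-c_\mu\mu,\mu^*)$.
\item Suppose $\mu=\nu^p$. Since $(1-c^{1/p}\nu)^p\equiv1-c\mu\pmod{p\nu}$, the terms involving $\mu$ lie in $S(p\nu B)$. Here $w(p\nu)>w(\mu)$, because $w(p)=(p-1)w(\lambda)$.
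\end{itemize}
Each step creates only monomials of higher order. We end with
\begin{equation}\label{eq:normal}
\gamma=r(s,t)+\sum_{\mu\in\Sigma}(1-c_\mu\mu,\mu^*)+\delta
\end{equation}
Here $\Sigma$ is a finite set of monomials that are not $p$-th powers and satisfy $w(\mu)<w(\lambda^p)$, and $\delta$ is a sum of terms with $w(\mu)\ge w(\lambda^p)$. Apart from the discarded terms, all identities used hold over $\Frac B$.

\begin{proof}[Proof of theorem~\ref{thm:local}]
If $v(s)$ and $v(t)$ are rationally independent, take $w=v$. Then either $\gamma=\delta$ or lemma~\ref{lemma:symbol} applies, and we are done.

Otherwise write $v(s):v(t)=m:n$ in lowest terms. Let $C$ be the monomial valuation with weights $(m,n)$, which appears on a model after blowing up corners. Its residue field is generated over a finite field by $u=t^m/s^n$. Let $s'$ be a Laurent monomial of weight $1$. The center $P'$ of $v$ on this model is a point of $C$ where $u\ne0,\infty$. In the henselized local ring $B'$ of $P'$, both $s$ and $t$ are units times powers of $s'$.

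After one such step, we may therefore assume that $\pi$ and all entries of our symbols lie in $B[1/s]^\times$. Write $\lambda^pB=s^{e'}B$, and let $w$ be the lexicographic order on the exponents $(i,j)$. Our sum of symbols is unramified along $t=0$. Taking the residue of \eqref{eq:normal} there shows that $r\equiv0\pmod p$ and that every $\mu\in\Sigma$ is divisible by $t$. If $\Sigma$ is empty we are done. Otherwise let $\mu_0=s^it^j$ be its first element. We use induction on the pair $(j,\,e'-i)$, ordered lexicographically.

If $j=1$, then $\mu_0$ divides all of $\Sigma$. So either $v(\mu_0)<v(\lambda^p)$ and lemma~\ref{lemma:symbol} applies, or all terms are split by an unramified extension of degree at most $p$.

Let $j>1$. We may assume that $v(s):v(t)=m:n$, and we pass to $C$ and $B'$ as above. Let $i'$ be the least weight of an element of $\Sigma$; note that $i'>mi$. If $i'\ge me'$, an unramified extension of degree at most $p$ again splits all terms. Suppose $i'<me'$. The $t$-exponents of the elements of weight $i'$ lie between $1$ and $j$. By \eqref{eq:form}, the leading form of \eqref{eq:normal} along $C$ is therefore
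$$u^d\,\Phi(u)\,\dlog u\wedge\dlog s',\qquad \Phi\ne0,\quad\deg\Phi\le(j-1)/m$$
for some integer $d$ and polynomial $\Phi$. Let $j'-1$ be its order of vanishing at $P'$.

Choose a second parameter $t'$ at $P'$, and bring \eqref{eq:normal} into normal form over $B'$. Only monomials divisible by $s'^{\,i'}$ arise, and the discarded terms have leading forms that vanish to high order at $P'$. A term with monomial $s'^{\,i'}t'^{\,h}$ has a leading form of order exactly $h-1$. Hence the new first monomial is $s'^{\,i'}t'^{\,j'}$. If $m>1$, then $j'\le1+(j-1)/m<j$. If $m=1$, then $j'\le j$, the number $e'$ is unchanged, and $i'>i$. In both cases the induction hypothesis applies.
\end{proof}

\section{Period and index for curves with good reduction}

In this section $X$ has a smooth model $\XX$.

\begin{theorem}\label{thm:perind}
If $p\ge2g$, then $\ind\alpha=\per\alpha$ for all $\alpha\in\Br(X)$.
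\end{theorem}

\begin{proof}
Classes of period prime to $p$ are cyclic by \cite{Ten}. By lemma~\ref{lemma:valuations}, theorem~\ref{thm:local} and corollary~\ref{cor:wild}, it remains to show that $\ind_C\beta$ divides $\per\beta$ when $\beta\in\Br(X)$ is $p$-primary and tame at a divisorial valuation $C$. Write $\beta$ at $C$ in terms of $A$ and $\chi$, as in \eqref{eq:witt}.

If $C=\XX_s$, then $\partial_C(\pi\cup\beta)=0$ by lemma~\ref{lemma:tree}. So $\chi$ splits $A$ by \eqref{eq:residue}, and $\ind_C\beta=|\chi|$.

Otherwise, blow up the successive centers of $C$ until it appears on a model $\XX'$. Let $P_1\in\XX_1$ be the last center that lies on only one component, and let $s,t\in F$ be parameters at $P_1$, with $s$ defining that component. The later centers are nodes. Hence $C$ is a monomial valuation in $s,t$, with coprime weights $(m,n)$. It is a projective line over $\kappa(P_1)$, and it meets the other components in at most two points, both rational over $\kappa(P_1)$.

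We have $\divisor_Ps=0$ for all $P\in C$ except one. By lemma~\ref{lemma:tree} and global reciprocity, $\partial_C(s\cup\beta)=0$, so $\chi$ splits $mA$. If $p\nmid m$, we again get $\ind_C\beta=|\chi|$.

Assume $p\mid m$. We claim that $\chi$ defines a constant field extension. To prove this we may make an unramified extension of $K$, so that $C$ has two $k$-rational points lying on no other component. Let $Q$ be one of them. Choose a regular horizontal divisor $Z=\Spec\OO_x$ crossing $C$ transversally at $Q$, where $x\in X$. Let $\mm_x$ be the maximal ideal of $\OO_x$, and $\mathfrak d$ its different over $R$.

First we check that every nonzero $\omega\in H^0(X,\Omega^1)$ satisfies
\begin{equation}\label{eq:order}
\ord_C\omega\ne-1
\end{equation}
as a rational section of the relative dualizing sheaf. At $P_1$ its divisor is defined by $s^d\varphi$, where $\varphi\bmod s$ vanishes to order at most $2g-2$. So $\ord_C\varphi=mi+nj$ with $0\le j\le2g-2$. The discrepancy of $C$ over $\XX_1$ is $m+n-1$, and therefore
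$$\ord_C\omega+1=md+(mi+nj)+(m+n)\equiv n(j+1)\not\equiv0\pmod p$$
Note also that no zero of $\omega$ specializes to $Q$, as it would have degree at least $p>2g-2$.

Now put $\mathcal N=H^0(Z,\OO(Z)|_Z)$, and consider the connecting map
$$\Delta\colon\mathcal N\to H^1(\XX',\OO)=H^1(\XX,\OO)\subset H^1(X,\OO)$$
Suppose that $\Delta(\mm_x\mathcal N)\ne\Delta(\mathcal N)$. Then some $K$-linear form is integral on $\Delta(\mm_x\mathcal N)$ but not on $\Delta(\mathcal N)$. By Serre duality it is given by $\Delta(z)\mapsto\Tr\Res_x(z\omega)$ for some $\omega$. By adjunction, $\Res_x(\mathcal N\omega)=\mm_x^{\ord_C\omega}\mathfrak d^{-1}$. This forces $\ord_C\omega=-1$, contrary to \eqref{eq:order}. So $\Delta(\mm_x\mathcal N)=\Delta(\mathcal N)$, and $\ker\Delta$ contains a generator of $\mathcal N$. That is, there is $h\in H^0(\XX',\OO(Z))$ whose restriction $\bar h$ to $C$ has a simple pole at $Q$ and no other pole.

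Let $P\ne Q$ be a point of $C$. The function $h$ is regular along the proper connected set $T_P$, so it is constant there. Let $f$ be a polynomial in $h$ over $R$ with $\bar f(P)\ne0$. Then $f$ is a unit along $T_P$, and so $\inv_P(\chi,\bar f)=0$ by lemma~\ref{lemma:tree}. Such $\bar f$ are dense in the local units at $P$, because $\bar h$ is a coordinate on $C$. Hence $\chi$ is unramified at $P$. The second choice of $Q$ shows that $\chi$ is unramified on the whole projective line $C$, which proves the claim.

Finally, let $P\in C$ lie on no other component. Lemma~\ref{lemma:tree}, applied to a local equation $f$ of $C$ at $P$, shows that $\chi_P$ splits $A_P$. The remaining points are rational, so $|\chi_P|=|\chi|$ there by the claim. Thus \eqref{eq:nak} gives $\ind_C\beta\le\max(|\chi|,|A|)\le\per\beta$.
\end{proof}

The bound on $p$ cannot be improved.

\begin{theorem}\label{thm:sharp}
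If $p<2g$, there are a $p$-adic curve $X$ of genus $g$ with good reduction and a class $\alpha\in\Br(X)$ of period $p$ and index $p^2$.
\end{theorem}

\begin{proof}
Take a hyperelliptic curve $\XX_s$ of genus $g$ over a finite field $k$ of characteristic $p$, a rational point $P_0$, and a regular form $\omega$ vanishing to order exactly $p-1$ at $P_0$. A Weierstrass point will do if $p$ is odd, and any other point if $p=2$. Lift the curve and a local parameter $t$ at $P_0$ to the Witt vectors of $k$. Let $\XX$ be the base change to the ring $R$ of a ramified field $K$ with residue field $k$.

Then $\XX\otimes R/\pi^2$ is the trivial deformation of $\XX_s$, so its Picard group is $\Pic(\XX_s)\oplus H^1(\XX_s,\OO)$. Let $\xi\colon\Pic(X)=\Pic(\XX)\to H^1(\XX_s,\OO)$ be the projection. Define $\alpha\in\Br(X)[p]$ by
$$\psi_\alpha=\tfrac1p\bigl(\deg+\Tr_{k/\FF_p}\langle\omega,\xi\rangle\bigr)$$
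Let $C$ be the monomial valuation at $P_0$ giving $\pi$ and $t$ the weights $p$ and $1$. Then $\kappa(C)=k(u)$ with $u=t^p/\pi$.

Let $x\in X$ specialize into $T_P$, for a place $P\ne\infty$ of $k(u)$. It is defined by a distinguished polynomial $q=t^d+q_1t^{d-1}+\dots+q_d$, whose roots have valuation at least $1/p$ times that of $\pi$. Up to a fixed sign, $\xi(x)$ is the class of the principal part $\sum_j\overline{(q_j/\pi)}\,t^{-j}$. The terms with $j>p$ vanish, and those with $j<p$ pair trivially with $\omega$. After scaling $\omega$ we get
$$\psi_\alpha(x)=\tfrac1p\bigl(d-\Tr_{k/\FF_p}\overline{(q_p/\pi)}\bigr)$$
If $P=0$, this is $d/p$. If $P\ne0$, then $p\mid d$ and $q/\pi^{d/p}$ reduces to the $n$-th power of the minimal polynomial of $u(P)$, where $n$ is the intersection multiplicity of $x$ with $C$. So $\psi_\alpha(x)=\frac np\Tr_{\kappa(P)/\FF_p}u(P)$.

Let $f$ be a unit at $C$. Then $\divisor_0f$ has degree $p\ord_0\bar f$. By lemma~\ref{lemma:tree},
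$$\inv_P\partial_C(f\cup\alpha)=\begin{cases}0&\text{if }P=0\\ \pm\frac1p\ord_P(\bar f)\Tr_{\kappa(P)/\FF_p}u(P)&\text{if }P\ne0,\infty\end{cases}$$
By global reciprocity, $\partial_C(f\cup\alpha)=0$ whenever $\bar f=1$. So $\alpha$ is tame at $C$, by lemma~\ref{lemma:kato}(ii). By \eqref{eq:residue}, its character $\chi$ is nontrivial and splits at $u=0$. On the other hand $\inv_0\partial_C(t\cup\alpha)=\pm1/p$, so $A$ is nontrivial at $u=0$. Hence $\ind_C\alpha=p^2$ by \eqref{eq:nak}, and $\ind\alpha=p^2$ by \cite{PS}.
\end{proof}

\section{Noncrossed products}

In this section $p$ is odd, $K/\QQ_p$ is unramified, and $X$ has a smooth model $\XX$. Our goal is the following result.

\begin{theorem}\label{thm:noncrossed}
Suppose that $p>2g$ and that $p$ does not divide the order of $\Pic^0(\XX_s)$. Let $\alpha\in\Br(X)$ have period $p^r$ with $r\ge2$, and suppose that its image in $\Br(X)/\Br(K)$ also has order $p^r$. Then the $F$-division algebra in the class $\alpha$ has degree $p^r$ and is a noncrossed product.
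\end{theorem}

Let $\hat F$ be the completion of $F$ along $\XX_s$. It has uniformizer $p$ and residue field $\kappa=k(\XX_s)$. We normalize all extensions of its valuation by $v(p)=1$. In a product of fields, an inequality for $v$ refers to every factor. Part (ii) of the next lemma is a small case of the results of Miki \cite{Miki} and Kurihara \cite{Kur} on cyclic extensions of absolutely unramified fields.

\begin{lemma}\label{lemma:cyclic}
Let $L/\hat F$ be a cyclic field extension of degree $p$ that is not unramified.
\begin{enumerate}[(i)]
\item There is $\Pi\in L$ such that $v(\Pi)=1/p$, $v(\Tr\Pi)=1$, and, writing $N(\Pi)=pc$,
$$N(1+\Pi Z)\equiv1+pc\,(Z^p-Z)\pmod{p^2}$$
as polynomials in $Z$.
\item If $L$ lies in a cyclic extension of degree $p^2$, then $\bar c\in\kappa^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ generate the Galois group. The integers of $L$ are generated by an element $\Pi$ that is either a uniformizer or a unit with inseparable residue. If $f$ is its minimal polynomial, there is no cancellation among the terms of $f'(\Pi)$. So $v(f'(\Pi))\le v(p\Pi^{p-1})$, which gives
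$$0<v(\sigma\Pi/\Pi-1)\le\frac1{p-1}<\frac2p$$
Hence $L$ is totally ramified, $\Pi$ is a uniformizer, and $v(\sigma\Pi/\Pi-1)=1/p$. The different has valuation $2-2/p$. Therefore $\Tr\mm_L=(p)$ and $\Tr\mm_L^2=(p^2)$.

The coefficients of $Z^2,\dots,Z^{p-1}$ in $N(1+\Pi Z)$ are traces of elements of $\mm_L^2$. So $N(1+\Pi Z)\equiv1+p(c'Z+cZ^p)\pmod{p^2}$, with $c,c'$ units. Write $\sigma\Pi/\Pi\equiv1+\Pi z_0\pmod{\mm_L^2}$, where $z_0$ is a unit of $\hat F$. Since this element has norm $1$, we have $c'z_0+cz_0^p\equiv0\pmod p$. Replacing $\Pi$ by $z_0\Pi$ gives (i).

For (ii), Albert's embedding criterion says that $\zeta=1+\lambda$ is a norm from $L(\zeta)$ to $\hat F(\zeta)$. The element $\Pi'=\lambda/\Pi$ is a uniformizer of $L(\zeta)$. Its norm is $\lambda^p/pc$, which is $-\lambda/c$ times a principal unit. The ramification break of $L(\zeta)/\hat F(\zeta)$ is $p-1\ge2$. So the norm of a principal unit has the form $1-\lambda z^p/c$ modulo $\lambda^2$ (\cite{Serre}, V.\S3). An element of norm $\zeta$ is a principal unit, and thus $\bar c=-\bar z^p$.
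\end{proof}

Now we pass to the curve. For $i\ge1$, let $J_i$ be the kernel of $\Pic(X)=\Pic(\XX)\to\Pic(\XX\otimes R/p^i)$. By Grothendieck's existence theorem, the exponential identifies $J_i$ with $p^iH^1(\XX,\OO)$. Hence
$$J_i=p^{i-1}J_1,\qquad J_i/J_{i+1}=H^1(\XX_s,\OO),\qquad \Pic^0(X)/J_1=\Pic^0(\XX_s)$$
Suppose that $\beta\in\Br(X)$ is such that $\psi_\beta|_{J_1}$ has order $p^i$, with $i\ge1$. By Serre duality, $\psi_\beta$ is given on $J_i/J_{i+1}$ by $\frac1p\Tr_{k/\FF_p}\langle\omega_\beta,-\rangle$, for a nonzero regular form $\omega_\beta$ on $\XX_s$.

\begin{lemma}\label{lemma:norms}
In this situation, let $M/F$ be a finite extension that splits $\beta$.
\begin{enumerate}[(i)]
\item There is no $y\in M\otimes\hat F$ with $v(y)\ge2/p$ and $v(\Tr y)=i$.
\item Suppose that $i=1$ and that $M/F$ is cyclic of degree $p$. Then $M\otimes\hat F$ is a field as in lemma~\ref{lemma:cyclic}, and $\bar c\,\omega_\beta=\dlog f$ for some $f\in\kappa^\times$.
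\end{enumerate}
\end{lemma}

\begin{proof}
Let $\YY$ be the normalization of $\XX$ in $M$; it is finite and flat over $\XX$. Since $\beta$ vanishes at every closed point of the generic fiber of $\YY$, the character $\psi_\beta$ kills all norms from $\Pic(\YY)$.

Let $U\subset\XX_s$ be an affine open set and $P\in U$. Let $\Lambda$ and $\Lambda'$ be the rings of functions over $U\smallsetminus P$ on the formal completions of $\XX$ and $\YY$. A unit $w\in\Lambda'$ is a cocycle for the covering $\{U,\,\XX_s\smallsetminus P\}$. It defines a line bundle on $\YY$, whose norm is defined by $N(w)$. Therefore
\begin{equation}\label{eq:res}
N(w)\equiv1+p^iz\pmod{p^{i+1}}\quad\Longrightarrow\quad\Tr_{\kappa(P)/\FF_p}\Res_P(\bar z\,\omega_\beta)=0
\end{equation}
Note that $\Lambda/p$ is dense in the completion of $\kappa$ at $P$.

For (i), we may assume by approximation that $y\in M$. Choose $U$ so that $y$ and $y^p/p^2$ are integral over it and $\Tr(y)/p^i$ is a unit on it. For $z\in\Lambda$ the series $w=\exp(yz)$ converges in $\Lambda'$, and $N(w)=\exp(z\Tr y)$. Then \eqref{eq:res} gives $\omega_\beta=0$, a contradiction.

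For (ii), if $M\otimes\hat F$ were split or unramified, it would contain an integral element of trace $1$. Multiplying it by $p$ would contradict (i). So lemma~\ref{lemma:cyclic} applies. Take $\Pi\in M$, and choose $U$ so that the congruence in that lemma holds over $U$. Put $\theta=\bar c\,\omega_\beta$, and let $\mathcal C$ be the Cartier operator. Applying \eqref{eq:res} to $w=1+\Pi z$, we get for all $z\in\Lambda$
$$0=\Tr\Res_P\bigl((\bar z^p-\bar z)\theta\bigr)=\Tr\Res_P\bigl(\bar z\,(\mathcal C\theta-\theta)\bigr)$$
Hence $\mathcal C\theta=\theta$, and $\theta$ is logarithmic by Cartier's theorem.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:noncrossed}]
The degree is $p^r$ by theorem~\ref{thm:perind}. Since $J_1$ has index prime to $p$ in $\Pic^0(X)$, the character $\psi_\alpha|_{J_1}$ has order $p^r$. Suppose there is a Galois maximal subfield. Its group is a $p$-group, so it contains a Galois extension $M/F$ of degree $p^2$. Over $M$ the index of $\alpha$ divides $p^{r-2}$. So $M$ splits $\beta=p^{r-2}\alpha$, and $\psi_\beta|_{J_1}$ has order $p^2$. There are two cases.

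Suppose that $M=M_1\otimes M_2$, with each $M_j$ cyclic of degree $p$. Each $M_j\otimes\hat F$ contains an element $y_j$ with $v(y_j)\ge1/p$ and $v(\Tr y_j)=1$. This is clear if the algebra is split or unramified, and otherwise it is lemma~\ref{lemma:cyclic}(i). Then $y=y_1y_2$ contradicts lemma~\ref{lemma:norms}(i).

Suppose that $M$ is cyclic. Its subfield of degree $p$ splits $p\beta$. By lemmas~\ref{lemma:norms}(ii) and~\ref{lemma:cyclic}(ii),
$$\omega_{p\beta}=h^p\dlog f\qquad\text{for some }f,h\in\kappa^\times$$
The form $\dlog f$ has at most simple poles. So at a zero of $h$, the nonzero regular form $\omega_{p\beta}$ would vanish to order at least $p-1>2g-2$, which is impossible. Hence $h$ is constant, and $\dlog f$ is regular and nonzero. This means that $\divisor f=pD$ for a divisor $D$ that is not principal. Then $D$ has order $p$ in $\Pic^0(\XX_s)$, contrary to our hypothesis.
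\end{proof}

There are many classes to which the theorem applies. Indeed, $X$ has a divisor of degree one, since $\XX_s$ does. The $p$-primary classes that vanish on it form a group dual to $J_1$, isomorphic to $(\QQ_p/\ZZ_p)^{g[K:\QQ_p]}$, and this group meets $\Br(K)$ trivially. All its elements outside the finite $p$-torsion subgroup are noncrossed products.

\begin{example}
Let $p$ be any odd prime, and let $E$ be the curve $y^2=x^3-x$ over $\QQ_p$. It has good reduction. The order of $E(\FF_p)$ is divisible by $4$ and is at most $2p+1$, so it is prime to $p$. Hence, for every $r\ge2$, each element of order $p^r$ in $H^1(\QQ_p,E)\subset\Br(E)$ is the class of a noncrossed product of degree $p^r$.
\end{example}

\section{Indecomposable algebras}

In this section $X$ is any $p$-adic curve and $\ell$ is any prime, possibly equal to $p$.

\begin{theorem}\label{thm:dec}
Let $D$ be a central division algebra over $F$ of degree $\ell^b>1$, with class $\alpha$. Then $\ind(\ell\alpha)$ is either $\ell^{b-1}$ or $\ell^{b-2}$, and the following are equivalent:
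\begin{enumerate}[(i)]
\item $D$ is decomposable;
\item $\ind(\ell\alpha)=\ell^{b-2}$;
\item $D\cong D_1\otimes D_2$, where $D_1\neq F$ is indecomposable and $D_2$ has degree $\ell$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $v$ is not divisorial, or if $\alpha$ is wild at $v$, then $\ind_v\alpha$ divides $\ell\ind_v(\ell\alpha)$, by theorem~\ref{thm:local} and corollary~\ref{cor:wild}. At the remaining $v$ it divides $\ell^2\ind_v(\ell\alpha)$, by \eqref{eq:nak}. With lemma~\ref{lemma:valuations}, this gives the first assertion. Clearly (iii) implies (i). Also (i) implies (ii), because multiplication by $\ell$ lowers the index of each factor.

Assume (ii), and let $\per\alpha=\ell^a$, so that $a\le b-1$. We will find a class $\gamma$ with $\ind\gamma\mid\ell$ and $\ind(\alpha-\gamma)\mid\ell^{b-1}$. This gives $D\cong D_1\otimes D_2$, with factors of degrees $\ell^{b-1}$ and $\ell$. Since $D_1^{\otimes\ell}$ has class $\ell\alpha$, the algebra $D_1$ is then indecomposable by the implication from (i) to (ii).

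Let $\Omega_0$ be the set of $v$ with $\ind_v\alpha=\ell^b$. By the first paragraph, it consists of divisorial valuations at which $\alpha$ is tame. For $C\in\Omega_0$ write $\alpha=A+(\chi,s)$ with $s\in F$. This decomposition spreads out to an \'etale neighborhood of $C$ with trivial residue extension, and $\Br(\OO^h_{\XX,P})=0$ for closed points $P$. So for all but finitely many $P\in C$,
\begin{equation}\label{eq:generic}
\alpha=(\chi_P,s)\quad\text{over }F_P
\end{equation}
where $\chi_P$ is unramified of order dividing $\ell^a$. In particular $\ind_P\alpha<\ell^b$, so $C$ is isolated in $\Omega_0$. As $\Omega_0$ is closed by lemma~\ref{lemma:valuations}, it is finite.

Call a place $P$ of $C\in\Omega_0$ \emph{critical} if $|\chi|\cdot|A_P|/|\chi_P|=\ell^b$. At such a place $\chi_P=0$, since otherwise \eqref{eq:nak} would give $\ind_C(\ell\alpha)\ge\ell^{b-1}$. So, over the henselization at the rank two valuation defined by $C$ and $P$, the class $\alpha$ is split by the constant extension of degree $\ell^a$. Choose a model on which the elements of $\Omega_0$ are disjoint components. After enough blow-ups, the constant extension of degree $\ell^a$ of $F_P$ splits $\alpha$ for each of the finitely many critical $P$.

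Fix $C\in\Omega_0$. Let $S\subset C$ be a nonempty finite set containing the points on other components, those with $A_P\ne0$, and those where \eqref{eq:generic} fails. Characters of prime order can be prescribed at finitely many independent discrete valuations, by Kummer theory and corestriction, or by Artin--Schreier theory. So there is $\chi'\in H^1(\kappa(C),\ZZ/\ell)$ that is unramified and nontrivial at the critical places and trivial at the other points of $S$. Likewise there is $\tilde\chi\in H^1(F,\ZZ/\ell)$ that restricts over $F_C$ to the unramified lift of $\chi'$.

Apply lemma~\ref{lemma:patch} to $(\tilde\chi,s)$, with $n_P=\ell$ at the critical points and $n_P=1$ at the other points of $S$. Let $\gamma$ be the sum of the resulting classes over all $C\in\Omega_0$. Over each $F_y$ at most one summand is nonzero, so $\ind\gamma\mid\ell$ by \eqref{eq:hhk}. By lemma~\ref{lemma:valuations}, it remains to check that $\ind_v(\alpha-\gamma)<\ell^b$ for all $v\in\Omega$. Let $y$ be the center of $v$.
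\begin{enumerate}[(a)]
\item If $y$ lies on no $C\in\Omega_0$, or is a non-critical point of $S$, then $\gamma$ vanishes at $v$ and $v\notin\Omega_0$.
\item If $y$ is critical, the constant extension of degree $\ell^a$ splits both $\alpha$ and $\gamma$.
\item If $y$ is a closed point of $C\smallsetminus S$, then $\alpha-\gamma=(\chi_y-\tilde\chi,s)$ over $F_y$. This has index dividing $\ell^a$.
\item If $y=C$, then $\alpha-\gamma=A+(\chi-\chi',s)$. Here $\chi\ne0$, because $\ind A\le\ell^a$. So $|\chi-\chi'|\le|\chi|\le\ell^a$. At critical places the local order of the character has risen from $1$ to $\ell$, and at the other places with $A_P\ne0$ it has not changed. By \eqref{eq:nak}, the index is less than $\ell^b$.\qedhere
\end{enumerate}
\end{proof}

The theorem restricts the indices of the successive multiples of a class. There is no further restriction.

\begin{theorem}\label{thm:sequences}
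Let $b_0>b_1>\dots>b_a=0$ be integers. There is $\alpha\in\Br(F)$ with $\ind(\ell^i\alpha)=\ell^{b_i}$ for $0\le i\le a$ if and only if $b_i-b_{i+1}\le2$ for $0\le i<a$.
\end{theorem}

\begin{proof}
Necessity follows from theorem~\ref{thm:dec}. Conversely, put $x_i=b_i-(a-i)$. Then $x_i-x_{i+1}\in\{0,1\}$ and $0\le x_i\le a-i$. Take any component $C$ of a model, a uniformizer $s\in F$ at $C$, and a character $\chi$ defining the constant field extension of degree $\ell^a$ of $\kappa(C)$. By Chebotarev's theorem there are places $P_0,\dots,P_a$ with $|\chi_{P_i}|=\ell^i$. Let $A\in\Br(\kappa(C))$ have an invariant of order $\ell^{i+x_i}$ at $P_i$ for $i<a$, the compensating invariant at $P_a$, and no others. Then $|A|$ divides $\ell^a$.

Consider formula \eqref{eq:nak} for $\ell^j(A+(\chi,s))$. The character has order $\ell^{a-j}$. The place $P_i$ contributes $\ell^{x_i}$ if $i\ge j$, and $\ell^{\max(0,\,x_i-(j-i))}$ if $i<j$. Both are at most $\ell^{x_j}$, with equality for $i=j$. So this class has index $\ell^{b_j}$ over $F_C$.

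Let $S\subset C$ consist of the $P_i$ and the points on other components, and put $U=C\smallsetminus S$. Both $A$ and $\chi$ are unramified on the affine curve $U$, so they lift to $\hat R_U$. Lemma~\ref{lemma:patch}, with all $n_P=\ell^a$, extends $A+(\chi,s)$ to a class $\alpha\in\Br(F)$. This class is trivial at all points off $C$. At every closed point of $C$ it is split by the constant extension of degree $\ell^a$, which is cyclic. Hence $\ind_y(\ell^j\alpha)$ divides $\ell^{a-j}$ for all $y\ne C$, and \eqref{eq:hhk} gives $\ind(\ell^j\alpha)=\ell^{b_j}$.
\end{proof}

By theorem~\ref{thm:dec}, the indecomposable algebras are those with $b_0-b_1=1$. We conclude:

\begin{corollary}
Let $X$ be a $p$-adic curve, $\ell$ a prime, and $a\ge1$. There is an indecomposable division algebra of period $\ell^a$ and index $\ell^b$ over $K(X)$ if and only if $a\le b\le2a-1$.
\end{corollary}

\end{document}
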